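\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\def\endpf{\hfill$\Box$\medskip}
\def\Re{\mathop{\rm Re}}
\def\Im{\mathop{\rm Im}}
\def\e{\varepsilon}
\def\om{\omega}
\def\La{\Lambda}
\def\la{\lambda}
\def\vr{\varrho}
\def\pa{\partial}
\def\bu{\mathbf u}
\def\bv{\mathbf v}
\def\bw{\mathbf w}
\def\be{\mathbf e}
\def\bff{\mathbf f}
\def\bU{\mathbf U}
\def\bN{\mathbf N}
\def\cS{\mathcal S}
\def\cD{\mathcal D}
\def\cG{\mathcal G}
\def\cF{\mathcal F}
\def\tx{\tilde x}
\def\step#1{\medskip{\it Step #1.}}

\begin{document}

\title{\bf Failure of logarithmic decay for cubic hyperbolic equations with boundary damping}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Any nontrivial damping forces the smooth solutions of a linear hyperbolic equation to decay at least logarithmically. We show that a defocusing cubic term can destroy the decay altogether. On a planar annulus, with smooth coefficients and with either boundary or internal damping, we construct arbitrarily small smooth solutions which keep any prescribed fraction, less than one, of their energy for all time. They converge weakly to zero, and their energy escapes to infinite frequency through a cascade driven by the damping itself. In the same geometry, logarithmic decay of small solutions holds for all sufficiently high powers.
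\end{abstract}

\noindent{\bf 2020 Mathematics Subject Classification}. Primary 93D20; Secondary 35B40, 35L71.

\medskip

\noindent{\bf Key Words}. Logarithmic stability, semilinear hyperbolic equations, boundary damping, energy cascade, Fermi golden rule.

\section{Introduction and main results}

Let $\Omega\subset\mathbb R^2$ be a smooth bounded domain with outer unit normal $\nu$. Let $(a^{jk})$ be a smooth, real, symmetric and positive definite matrix on $\overline\Omega$, and put $\mathcal P=\sum_{j,k}\pa_k(a^{jk}\pa_j)$. The letters $C$ and $c$ stand for positive constants whose values may change, and $f\asymp g$ means $cg\le f\le Cg$.

Fix $\mu>0$, an odd integer $p\ge3$, and smooth nonnegative functions $a$ on $\pa\Omega$ and $a_0,q$ on $\overline\Omega$. We consider real solutions of
\begin{equation}\label{main}
\left\{\begin{array}{ll}
u_{tt}-\mathcal Pu+\mu u+a_0(x)u_t+q(x)u^p=0&\mbox{in }\mathbb R^+\times\Omega,\\[1mm]
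\sum_{j,k}a^{jk}\pa_ju\,\nu_k+a(x)u_t=0&\mbox{on }\mathbb R^+\times\pa\Omega,\\[1mm]
(u(0),u_t(0))=(u^0,u^1)&\mbox{in }\Omega.
\end{array}\right.
\end{equation}
This system is globally well posed in $H=H^1(\Omega)\times L^2(\Omega)$, and its energy
$$
E(t)=\frac12\int_\Omega\Big(u_t^2+\sum_{j,k}a^{jk}\pa_ju\,\pa_ku+\mu u^2+\frac{2q}{p+1}u^{p+1}\Big)dx
$$
is nonincreasing. Let $A$ be the generator of the linear part.

For $q=0$, any nontrivial damping gives
\begin{equation}\label{log}
E(t)^{1/2}\le\frac C{\ln(2+t)}\|(u^0,u^1)\|_{D(A)}.
\end{equation}
Estimates of this kind are due to Lebeau \cite{L}, Lebeau and Robbiano \cite{LR} and Burq \cite B for smooth coefficients, and to Fu \cite{Fu} for coefficients and boundaries of class $C^2$. They do not require the geometric control condition of \cite{BLR}.

For defocusing subcritical equations, stabilization is known under geometric control and a unique continuation property; see \cite{Z,DLZ,JL1}. Joly and Laurent \cite{JL2} obtained the first results without geometric control. Their proof that trajectories are precompact needs a linear decay rate which is integrable in time, so it does not apply when only (\ref{log}) is available. This leaves the question whether an arbitrary damping stabilizes a defocusing power nonlinearity, at the rate (\ref{log}) or at least without a rate. Our main result answers it in the negative, even for small smooth data.

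\begin{theorem}\label{T1}
There exist an annulus $\Omega$, a matrix $(a^{jk})$ as above, $\mu\in[1,2]$ and $0\le q\in C_0^\infty(\Omega)$ with the following property. Let $p=3$, let $a_0=0$, and let $a$ be a suitable positive constant on the outer circle and zero on the inner one. Then for every $k\in\mathbb N$ and $\eta_0\in(0,1)$, system (\ref{main}) has a solution $u\in C^\infty([0,\infty)\times\overline\Omega)$ with $0<\|(u^0,u^1)\|_{C^k}\le\eta_0$ and
\begin{equation}\label{nodecay}
E(t)\ge(1-\eta_0)E(0),\qquad\forall\;t\ge0.
\end{equation}
Moreover, $(u,u_t)(t)\rightharpoonup0$ in $H$ as $t\to\infty$, and $\|(u,u_t)(t)\|_{H^2\times H^1}\ge c\ln t$.

There is also such an example with $a=0$ and with $a_0>0$ near the outer circle.
\end{theorem}

Thus a damped, defocusing, subcritical wave equation on a bounded domain can have smooth trajectories which are not precompact in the energy space. In the example, every ray through the support of $q$ reaches the damping, forward or backward in time. The next result shows that the failure depends on the strength of the nonlinearity.

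\begin{theorem}\label{T2}
In the examples of Theorem \ref{T1}, estimate (\ref{log}) holds for the linear equation. It also holds for (\ref{main}) if $p$ is large enough and the data are small in $D(A)$.
\end{theorem}

The mechanism is as follows. We use trapped waves with angular momenta $m_j=2^j+1$ and frequencies $\om_j\asymp2^j$. The $j$-th wave has exponentially small size $\vr_j$ on the support of $q$, and size about $\vr_j^{4+\e}$ at the damped boundary. Two quanta of this wave can merge into one quantum of the next wave. In doing so they emit a wave of bounded frequency $2\om_j-\om_{j+1}$, which the damping absorbs. The process is therefore irreversible and needs no exact resonance. Its rate, about $\vr_j^8$, exceeds the linear decay rate $\vr_j^{8+2\e}$. It costs a fraction $O(2^{-j})$ of the energy, and these costs are summable.

A single step of this process is the nonlinear Fermi golden rule of Soffer and Weinstein \cite{SW}, with absorption in place of radiation. That damping can promote a cascade was discovered by G\'erard and Grellier \cite{GG} for the Szeg\H o equation, by means of its Lax pair; see also \cite{GGH}. That logarithmic decay may signal nonlinear instability has been suggested in general relativity, for instance in \cite K. For Hamiltonian cascades we refer to \cite{CKSTT,HPTV,Ch}. We use the mass to remove resonances as in \cite{Ba}, and we derive balance laws from phase invariance in the spirit of \cite{CHL}. The main work is to control infinitely many steps, and all competing modes, for infinite time.

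Our coefficient $q$ vanishes near the trapped rays, and our data are specially chosen. We do not know whether the same phenomenon occurs for $q\equiv1$, or for an open set of smooth data.

The paper is organized as follows. Section \ref{s2} describes the example and collects the preliminary estimates. Section \ref{s3} establishes balance laws for the trapped modes. Sections \ref{s4} and \ref{s5} contain the proofs of the two theorems. We take $p=3$ except in Section \ref{s4}, and we treat boundary damping until the last step of Section \ref{s5}.

\section{Some preliminaries}\label{s2}

Let $R$ be a large absolute constant, and put $y_0=R+1$, $y_1=R+2$, $y_2=R+3$. Fix $W_0\in C^\infty([0,2R])$ such that
\begin{equation}\label{W}
\begin{gathered}
W_0=y^2\mbox{ on }[0,2],\qquad W_0\le4.4\mbox{ on }[0,R],\qquad 10^4\le W_0\le10^4+1\mbox{ on }[y_0,2R],\\
W_0'>0\mbox{ on }(0,y_0),\qquad W_0'<0\mbox{ on }(y_0,2R],\qquad W_0''(y_0)<0.
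\end{gathered}
\end{equation}
Put $W=s+W_0$. The parameters $s\in[0.5,0.6]$, $\mu\in[1,2]$ and $Y\in[y_2+2,2R]$ will be chosen below. Let $q=q(y)\ge0$ be smooth, with support $[y_1,y_2]$. On $(0,Y)\times\mathbb T$ we study
\begin{equation}\label{eq}
u_{tt}-u_{yy}-Wu_{\theta\theta}+\mu u+qu^3=0,\qquad u_y|_{y=0}=0,\quad(u_y+u_t)|_{y=Y}=0.
\end{equation}
The map $x=\sqrt{2(y+1)}(\cos\theta,\sin\theta)$ preserves area. It turns (\ref{eq}) into (\ref{main}) on an annulus, where $(a^{jk})$ has radial eigenvalue $|x|^{-2}$ and angular eigenvalue $|x|^2W$, and $a=|x|^{-1}$ on the outer circle.

We normalize the measure of $\mathbb T$ to one, and give $H$ the norm
$$
\|(v^0,v^1)\|^2=\int\big(|v^0_y|^2+W|v^0_\theta|^2+\mu|v^0|^2+|v^1|^2\big).
$$
With $\bu=(u,u_t)$ and $\bN(\bu)=(0,-qu^3)$, equation (\ref{eq}) reads $\dot\bu=A\bu+\bN(\bu)$. The operator $A$ generates a contraction semigroup and has compact resolvent. Let $A_m$ be its restriction to the sector of functions proportional to $e^{im\theta}$, and let $P_{\le M}$, $P_{>M}$ be the projections on $|m|\le M$, $|m|>M$. Put $Q=[y_1,y_2]\times\mathbb T$. When a pair $(m,\om)$ is under discussion, we write $\La=2+|m|+|\om|$.

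We begin with two estimates for ordinary differential equations.

\begin{lemma}\label{ode}
Let $-v''+Vv=F$, where $V$ is real and smooth and $|V|\le C\La^2$.

i) If $V$ is nondecreasing on $[0,\ell]$, $\ell\le 2R$, then
$$\|v\|_{C^1[0,\ell]}\le\La^C\big(|v(0)|+|v'(0)|+|v'(\ell)|+\|F\|_{L^2}\big).$$

ii) Let $V=m^2W+\mu-\om^2$ on $[0,Y]$. If $\|v\|_{L^2}\le1$ and $|v(Y)|+|v'(Y)|+\|F\|_{L^2}\le\eta\le1$, then $\|v\|_{C^1[y_0,Y]}\le\La^C\eta^c$.
\end{lemma}

{\it Proof.} i) Where $V\le0$, the energy $|v'|^2-V|v|^2$ has derivative at most $2|F||v'|$. This bounds $v'$, and hence $v$, on that interval. On the remaining interval, multiply the equation by $\bar v$ and integrate. Since $V\ge0$ there, this bounds $\|v'\|_{L^2}$. The equation then gives the $C^1$ bound.

ii) If $V(y_0)\le0$, use the same energy, starting from $Y$. Otherwise let $\xi^2=V(y_0)$, $\xi>0$, and let $[y_0,y_0+\ell]$ be the part of $[y_0,Y]$ where $V\ge0$. The energy argument on $[y_0+\ell,Y]$ and Gronwall's inequality give
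$$\|v\|_{C^1[y_0,Y]}\le\La^Ce^{\xi\ell}\eta.$$
So we may assume $\xi\ell\ge1$. By (\ref W) we have $\xi\ge c|m|\ell$, and hence $V\ge\xi^2/2$ for $|y-y_0|\le c\ell$. The maximum principle on this interval gives $|v'(y_0)|\le\La^C(e^{-c\xi\ell}+\eta)$. By i), read from right to left, $\|v\|_{C^1[y_0,Y]}$ obeys the same bound. The smaller of the two bounds is at most $\La^C\eta^c$.\endpf

Next, consider $-\pa_y^2+m^2W+\mu$ on the well $(0,y_0)$, with Neumann conditions. Denote its eigenvalues, in increasing order, by $\om_a^2$, where $\om_a>0$, $a=(m,l)$ and $l\ge0$. From now on the letters $a,b$ denote such {\it modes}, and $m_a=m$. Let $\phi_a$ be the real normalized eigenfunction, and put
$$\beta_a=|\phi_a(y_0)|.$$
We call $-a=(-m,l)$ the {\it mirror} of $a$, and $[a]=\{a,-a\}$ a {\it pair}. We have $\om_a\ge\max(1,c|m_a|)$, and at most $CL^2$ modes have $\om_a\le L$.

Extend $\phi_a$ to $y>y_0$ as $\phi_a(y_0)$ times a fixed cutoff function, equal to one near $y_0$ and to zero for $y\ge y_1$. Put $\bff_a=(\phi_a,-i\om_a\phi_a)e^{im\theta}$.

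\begin{lemma}\label{spec}
There are $c_0\in(0,1/4]$, $K$ and $C$, independent of $s,\mu,Y$, such that the following holds.

i) In each sector the $\om_a$ are separated by at least $\La^{-C}$, and $\beta_a\ge e^{-C\La}$. If $\beta_a<y_0^{-1/2}$, then $\om_a\le C|m_a|$. For real $|\om|\ge C(1+m^2)$ one has $\|(A_m+i\om)^{-1}\|\le C$.

ii) If $\om\ge0$, $\|\bv\|=1$ and $\|(A_m+i\om)\bv\|\le\eta\le1$, then for some $a=(m,l)$,
$$|\om-\om_a|+\beta_a+{\rm dist}(\bv,\mathbb C\bff_a)\le\La^C\eta^{c_0}.$$

iii) Call $a$ {\rm trapped} if $\beta_a\le(2+\om_a)^{-K}$. In this case $A_m$ has a simple eigenvalue $\la_a=\la_{-a}$, with eigenvector $\be_a=(e_a,\la_ae_a)e^{im\theta}$, $\|e_a\|_{L^2}=1$, such that
$$|\la_a+i\om_a|+\|\be_a-\bff_a\|\le\La^C\beta_a.$$
The spectral projection $\bv\mapsto(\pi_a\bv)\be_a$ is within $\La^C\beta_a$ of the orthogonal projection on $\mathbb C\bff_a$. On its kernel, $\|(\la-A_m)^{-1}\|\le\La^C$ for $|\la+i\om_a|\le\La^{-C}$. The numbers
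$$\sigma_a=\max_{[y_1,y_2]}|e_a|,\qquad d_a=-2\Re\la_a$$
satisfy, for all $F$ supported in $Q$,
\begin{equation}\label{sig}
\begin{gathered}
\sigma_a\le\La^C\beta_a\le\om_a^{-6}\beta_a^{3/4},\qquad d_a=(1+O(\La^C\beta_a))|e_a(Y)|^2,\\
|\pi_a(0,F)|\le C\sigma_a\|F\|_{L^2}.
\end{gathered}
\end{equation}
\end{lemma}

{\it Proof.} i) For the gap, apply Lemma \ref{ode} i) to a normalized combination of two eigenfunctions which vanishes at $0$. The lower bound on $\beta_a$ is Gronwall's inequality. If $\om_a^2>m^2W(y_0)+\mu$, then $\phi_a^2+\phi_a'^2/(\om_a^2-m^2W-\mu)$ is nondecreasing on $[0,y_0]$, so $\beta_a\ge y_0^{-1/2}$. The same bound holds for $a=(0,0)$.

Now let $\bv=(v^0,v^1)$ have norm one and $\|(A_m+i\om)\bv\|\le\eta\le1$. Since $\Re\langle A\bv,\bv\rangle=-|v^1(Y)|^2$, we have
\begin{equation}\label{diss}
|v^1(Y)|=|v^0_y(Y)|\le\eta^{1/2}.
\end{equation}
Also $(\pa_y\pm i\om)(v^1\pm v^0_y)=O(\eta+(1+m^2)/|\om|)$ in $L^2$. Integration from $Y$ gives the last assertion of i).

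ii) By coercivity we may assume $\om\ge1/2$. By (\ref{diss}) and Lemma \ref{ode} ii), $v^0=O(\La^C\eta^{c_0})$ in $C^1[y_0,Y]$. Hence, on $(0,y_0)$, $v^0$ solves the Neumann eigenvalue equation up to errors of this size. By the gap in i), $\om$ is close to some $\om_a$, and $v^0$ is close in $H^1$ to a multiple of $\phi_a$. Evaluation at $y_0$ bounds $\beta_a$.

iii) Both $(A_m+i\om_a)\bff_a$ and $(A_m+i\om_a)^*\bff_a$ are $O(\La^C\beta_a)$. So $A_m$ differs by a bounded operator of this size from $(-i\om_a)\oplus A'$, where $A'$ is its compression to $\bff_a^\perp$. By i) and ii), $\|(A'+i\om_a)^{-1}\|\le\La^C$. For large $K$, the assertions on the eigenvalue, the projection and the resolvent follow from a Neumann series on a circle of radius $\La^{-C}$. Finally, (\ref{sig}) follows from the dissipation identity and the formula
$$
\Big(2\la_a\int e_a^2dy+e_a(Y)^2\Big)\pi_a\bv=\int(\la_av^0+v^1)e_a\,dy+v^0(Y)e_a(Y),
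$$
valid in the sector $m$.\endpf

Let $\cG_{m,\la}(y,y')$ be the Green function of $-\pa_y^2+m^2W+\mu+\la^2$ with the conditions $v'(0)=0$, $v'(Y)+\la v(Y)=0$. Suppose that $\om\ge0$ is at distance at least $\eta\in(0,1]$ from all $\om_{m,l}$. Then Lemma \ref{spec} ii) gives
\begin{equation}\label{res}
\|(\la-A_m)^{-1}\|+\sup|\cG_{m,\la}|\le(\La/\eta)^C\qquad\mbox{for }|\la+i\om|\le(\eta/\La)^C.
\end{equation}
For the pointwise bound, use the symmetry of $\cG$ to pass from $L^2\to L^\infty$ to $L^1\to L^2$, and then use the equation.

We fix once and for all
$$\delta=c_0/40,\qquad\e=\delta/100.$$
For small $\kappa>0$ and large $T$, put
\begin{equation}\label{ST}
M=T^\kappa,\qquad\cS_T=\{a:\ |m_a|\le M,\ \beta_a\le T^{-2\delta}\}.
\end{equation}
These modes are trapped, and there are at most $CM^2$ of them. Let $H_T$ be the subspace of $P_{\le M}H$ annihilated by the spectral projections on $\be_a$ and $\overline{\be_a}$, $a\in\cS_T$. By Lemma \ref{spec}, $\|(A+i\om)\bv\|\ge M^{-C}T^{-1/20}\|\bv\|$ on $H_T$ for all real $\om$. Wei's theorem \cite[Theorem 1.3]{We} states that a contraction semigroup whose generator has such a lower bound $\gamma$ has norm at most $e^{\pi/2-\gamma t}$. Hence, for small $\kappa$,
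\begin{equation}\label{bath}
\|e^{tA}\|_{\mathcal L(H_T)}\le5\exp(-tT^{-1/16}).
\end{equation}

We now choose $s$ and $\mu$. The function $f(m,l)=\sqrt{sm^2+4ml}$ is homogeneous of degree one. Put
$$
c_*=f(1,1/8)=\sqrt{s+1/2},\qquad(g_1,g_2)=\nabla f(1,1/8),\qquad\om_\circ=g_1+g_2/4>0.
$$
These numbers do not depend on $\mu$.

\begin{lemma}\label{nonres}
For almost every $(s,\mu)$ the following holds for all $L\ge2$.

i) For each $r$ there is $C_r$ such that $|\sum k_{[a]}\om_a|\ge L^{-C_r}$ whenever the sum runs over distinct pairs with $\om_a\le L$, and the $k_{[a]}$ are integers with $0<\sum|k_{[a]}|\le r$.

ii) $|g_1m+g_2l-\om_a|\ge L^{-C}$ if $m\in\mathbb Z$, $l\in\frac14\mathbb Z$ and $|m|,|l|,\om_a\le L$.

iii) The solution of $\varphi''=(W+\mu-\om_\circ^2)\varphi$, $\varphi(0)=1$, $\varphi'(0)=0$, has $\varphi(y_1)\ne0$.
\end{lemma}

{\it Proof.} The number $\om_a^2-\mu-sm_a^2$ does not depend on $(s,\mu)$. By Lemma \ref{spec} i) and the Borel--Cantelli lemma, for almost every $s$ we have $|\om_a^2-\om_b^2|\ge L^{-C}$ for distinct pairs with frequencies at most $2L$. Fix such an $s$.

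Let $F(\mu)$ be a sum as in i). Since $\pa_\mu^h\om_a$ is a nonzero constant times $\om_a^{1-2h}$, a Vandermonde determinant gives $\max_{1\le h\le r}|F^{(h)}|\ge L^{-C}$. Each derivative of $F$ of positive order is bounded. So $[1,2]$ splits into $L^C$ intervals, on each of which one derivative stays above $L^{-C}$ in modulus. It follows that $\{|F|\le\eta\}$ has measure at most $L^C\eta^{1/r}$. There are at most $L^C$ such sums, and the Borel--Cantelli lemma along dyadic $L$ gives i). The same argument with $\pa_\mu\om_a=1/(2\om_a)$ gives ii). Condition iii) excludes only countably many $\mu$.\endpf

Fix such $(s,\mu)$. None of these conditions involves $Y$. Define
$$
\Phi_y(m,\om)=\int_0^y(m^2W-\om^2)_+^{1/2}dy',\qquad S(y)=\Phi_y(1,c_*),
$$
and choose $Y$ by
\begin{equation}\label{Y}
S(Y)=(4+\e)S(y_1).
\end{equation}
We have $1.8(R-2)\le S(R)\le2R$ and $S(y_2)-S(R)\le303$. Thus, for large $R$,
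\begin{equation}\label{geo}
y_2+2\le Y\le2R-1,\qquad S(y_0)>0.99S(y_1),\qquad100(Y-y_2)\ge2.9S(y_2).
\end{equation}

\begin{lemma}\label{wkb}
Let $m$ be large and $0.9\le\om_a/(c_*m)\le1.1$, where $a=(m,l)$. Then $a$ is trapped, $\om_a=f(m,l+\frac14)+O(1/m)$, and
$$\beta_a\asymp e^{-\Phi_{y_0}(m,\om_a)},\qquad|e_a(Y)|\asymp e^{-\Phi_Y(m,\om_a)}.$$
On $[y_1,Y]$ one has $|e_a(y)|\le Ce^{-\Phi_y(m,\om_a)}$. On $[y_1,y_2]$, up to a constant phase and a factor $1+o(1)$, $e_a$ is a positive function comparable to $e^{-\Phi_y(m,\om_a)}$.
\end{lemma}

{\it Proof.} There is a single turning point. It is simple and stays in a compact subset of $(0,2)$. The eigenfunctions decay exponentially beyond it, so min-max comparison with the harmonic oscillator gives $\om_a^2=\mu+sm^2+(4l+1)m+O(e^{-cm})$.

By the uniform Airy approximation \cite[Chapter 11, \S3]{O}, the equations for $\phi_a$ and $e_a$ each have two solutions equal to
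$$(W-\om_a^2/m^2)^{-1/4}e^{\mp\Phi_y(m,\om_a)}(1+o(1))\qquad\mbox{for }y\ge2,$$
with the corresponding asymptotics for the derivatives. The decaying solution has $L^2$ norm comparable to one. For $\phi_a$, the Neumann condition makes the two components asymptotically equal at $y_0$. For $e_a$, the condition $e_a'+\la_ae_a=0$ makes their ratio at $Y$ equal to $(\xi+i\om_a)/(\xi-i\om_a)+o(1)$, where $\xi^2=m^2W(Y)-\om_a^2$. This ratio is bounded and stays away from $-1$. The assertions follow.\endpf

The {\it chain} consists of the modes $(2^j+1,2^{j-3})$ with $j$ large. We denote such a mode simply by $j$, and its mirror by $-j$. Put
$$\vr_j=e^{-2^jS(y_1)},\qquad q_j=\int q(y)e^{-2^{j+2}S(y)}dy.$$
Then $\vr_{j+1}=\vr_j^2$ and $q_j\le C\vr_j^4$. By Lemma \ref{wkb}, (\ref Y) and (\ref{geo}),
\begin{equation}\label{chain}
\begin{gathered}
\om_j=2^jc_*+\om_\circ+O(2^{-j}),\qquad\sigma_j\asymp\vr_j,\qquad\vr_j\le\beta_j\le\vr_j^{0.99},\\
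d_j=\vr_j^{8+2\e+o(1)},\qquad q_j=\vr_j^{4+o(1)}.
\end{gathered}
\end{equation}

The next two lemmas show that no competing interaction is stronger than the intended one by more than a constant factor. Put
$$
\Psi(m,\om)=(Y-y_2)(100|m|-|\om|)_+,\qquad g(m,\om)=m+\min\Big\{0.1\Big(m-\frac\om{c_*}\Big),\,1.2\Big(m-\frac\om{c_*}\Big)\Big\}.
$$

\begin{lemma}\label{kin}
i) Let $|\Re\la|\le1$ and $-v''+(m^2W+\mu+\la^2)v=F$ on $[y_2,Y]$. Then
$$|v(Y)|\le C\big(e^{-\Psi(m,\Im\la)}\|v\|_\infty+\|F\|_\infty+|v'(Y)+\la v(Y)|\big).$$

ii) For $y\in[y_1,y_2]$, real $m,m'$ and $\om,\om'\ge0$, one has $\Phi_y(m,\om)\ge S(y)g(m,\om)$ and
$$
g(m,\om)+\frac{\Psi(m',\om')}{S(y)}\ge m+m'+0.7|m'|+0.05\om'-1.2\Big|m+m'-\frac{\om+\om'}{c_*}\Big|.
$$
\end{lemma}

{\it Proof.} i) We may assume that $\xi=100|m|-|\Im\la|\ge2$. Then $|v|''\ge\xi^2|v|-|F|$ in the sense of distributions, and $|v|'(Y)\le|v(Y)|+|v'(Y)+\la v(Y)|$. Multiply by $\sinh\xi(y-y_2)$ and integrate by parts.

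ii) Since $g\le0$ for $\om\ge2c_*m$, it suffices to prove the first inequality for $m=1$ and $\om=c_*w$, $0\le w\le2$. We compare the integrand of $\Phi_y$ with that of $S$.

For $w\le1$, their ratio is at least $1+0.11(1-w)$ on $[0,R]$, where $W\le5$. It is at least one elsewhere. For $w\ge1$, concavity shows that the ratio is at least $2-w$ on $[2,y]$, where $W\ge4c_*^2$. The integral over $[0,2]$ is a Lipschitz function of $w\ge1$. As $R$ is large, the first inequality follows in both cases.

The function $\min\{0.1x,1.2x\}$ is superadditive and has Lipschitz constant $1.2$. Hence
$$g(m,\om)\ge m+m'-2.2|m'|+0.1\om'/c_*-1.2|m+m'-(\om+\om')/c_*|.$$
By (\ref{geo}), $\Psi(m',\om')\ge2.9S(y)(|m'|-0.01\om')$. Add the two bounds.\endpf

\begin{lemma}\label{coup}
Let $j$ be large.

i) The function $\psi_j=-3\int\cG_{1,\,2\la_j+\bar\la_{j+1}}(\cdot,y)\,q\,e_j^2\bar e_{j+1}dy$ satisfies $|\psi_j(Y)|\asymp q_j$.

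ii) Let $(m^*,\om^*,e^*)$ be one of the triples
\begin{gather*}
(2m_j,\,2\om_j,\,e_j^2),\qquad(m_{j+1}-m_j,\,\om_{j+1}-\om_j,\,e_{j+1}\bar e_j),\\
(m_{j+1}+m_j,\,\om_{j+1}+\om_j,\,e_{j+1}e_j).
\end{gather*}
For a trapped mode $b$, put $m'=m^*-m_b$, $\om'=\om^*-\om_b$ and $\La'=2+|m'|+|\om'|$. Assume that $\om'>0$, that $\om'\ne\om_{m',l}$ for all $l$, and that $|\la+i\om'|\le\La'^{-C}$. Then $v=\int\cG_{m',\la}(\cdot,y)\,q\,e^*\bar e_b\,dy$ satisfies
$$|v(Y)|\le Cq_j\exp\big(-\La'-S(y_1)|m'|/2\big).$$
For the third triple there is an additional factor $\vr_j^2$. The constants do not depend on $j$ or $b$.
\end{lemma}

{\it Proof.} i) The kernel at $(Y,y)$ tends uniformly to $\varphi(y)/(\varphi'(Y)-i\om_\circ\varphi(Y))$. By Lemma \ref{wkb}, up to a constant phase and a factor $1+o(1)$, $qe_j^2\bar e_{j+1}dy$ is a positive measure of mass comparable to $q_j$. It concentrates at $y_1$. Now use Lemma \ref{nonres} iii).

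ii) We first show that $\om'$ is at distance at least $\La'^{-C}$ from all $\om_{m',l}$. If $\La'\ge2^{cj}$, this follows from Lemma \ref{nonres} i) with $r=4$. If $\La'<2^{cj}$ with $c$ small, then Lemma \ref{wkb} applies to $b$. Taylor's formula for $f$ about the ray through $(1,1/8)$ gives
$$\om'=g_1m'+g_2l'+O(\La'^22^{-j}),\qquad l'\in\tfrac14\mathbb Z,\quad|l'|\le C\La'.$$
So the claim follows from Lemma \ref{nonres} ii). By (\ref{res}) and Lemma \ref{kin} i),
$$|v(Y)|\le\La'^Ce^{-\Psi(m',\om')}\int q|e^*e_b|dy.$$

Next we show that
\begin{equation}\label{eb}
|e_b(y)|\le C\exp\big(\La'-S(y)g(m_b,\om_b)\big),\qquad y\in[y_1,y_2].
\end{equation}
If $\om_b/(c_*m_b)\in[0.9,1.1]$, this follows from Lemmas \ref{wkb} and \ref{kin} ii). Otherwise $|m_b|+\om_b\le C\La'$, because $\om^*=c_*m^*+O(1)$. If then $\om_b\ge2c_*m_b$, we have $g\le0$, and a polynomial bound on $e_b$ suffices. In the remaining case the forbidden region is an interval extending to $Y$. Agmon's estimate gives $|e_b(y)|\le C_\eta\exp(\eta m_b-\Phi_y(m_b,\om_b))$ for every $\eta>0$. Its boundary term at $Y$ has the bounded coefficient $-\Re\la_b$, and is absorbed by the trace inequality. This proves (\ref{eb}).

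The second inequality of Lemma \ref{kin} ii) now gives
$$
|v(Y)|\le C\La'^Ce^{\La'}\int q|e^*|\exp\big(-S(y)(m^*+0.7|m'|+0.05\om')\big)dy.
$$
Here $|e^*|e^{-m^*S}\le Ce^{-4\cdot2^jS}$ for the first two triples, and $|e^*|e^{-m^*S}\le Ce^{-6\cdot2^jS}$ for the third. Since $S(y_1)$ is large, the assertion follows.\endpf

We define the transfer rate
\begin{equation}\label{gam}
\gamma_j=\frac{(2\om_j-\om_{j+1})|\psi_j(Y)|^2}{4\om_j^2\om_{j+1}}\asymp\frac{q_j^2}{\om_j^3}.
\end{equation}
Thus $\gamma_j=\vr_j^{8+o(1)}$, and $\gamma_j\le\vr_j^8$ for large $j$.

Finally, we need a bound on high angular frequencies whose growth in time does not depend on the order of regularity.

\begin{lemma}\label{reg}
For every $N$ there are $\eta_N,C_N>0$ with the following property. Let $u$ solve (\ref{eq}) with data in $D(A)$, and let $\sup_t\|u\|_{L^6(Q)}\le\eta_N$. If $\sup_t\|\bu(t)\|\le\eta$ and $\|P_{>M}\bu(0)\|\le\eta M^{-N}$ for all $M>0$, then
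$$
\|P_{>M}\bu(t)\|\le C_N\eta(1+t)^{1/2}M^{-N},\qquad\int_0^t\|P_{>M}(qu^3)\|_{L^2}dt'\le C_N\eta^3(1+t)M^{-N}.
$$
\end{lemma}

{\it Proof.} Work on a time interval $[0,t]$. Put $v=P_{>M}u$ and $F=-P_{>M}(qu^3)$. Let $X(M)$ be the norm of $v$ in $H^1((0,t)\times Q)$, and let $\|F\|$ be the space-time $L^2$ norm. The energy identity gives
$$
B:=\sup\|(v,v_t)\|^2+\iint_{y=Y}v_t^2\le C\eta^2M^{-2N}+C\|F\|X(M).
$$
Let $h(y)$ be smooth and nondecreasing, zero for $y\le y_0$, equal to $e^{-1/(y-y_0)}$ just to the right of $y_0$, and constant near $Y$. Assume also that $h'>0$ on $(y_0,y_2+1]$. The multiplier $hv_y+\frac12h'v$ gives
$$
\iiint\Big(h'v_y^2-\frac12hW'v_\theta^2-\frac14h'''v^2\Big)\le CB+C\|F\|X(M).
$$
For $y>y_0$ we have $-W'\ge c(y-y_0)$ and $|h'''|\le C(y-y_0)^{-6}h$. So half of the second term absorbs the third when $y-y_0\ge CM^{-2/7}$. On the remaining set, $|h'''|\le C_NM^{-2N}$. A multiplier $h_1(y)v$, with $h_1$ supported near $[y_1,y_2]$, then controls $v_t$ on $Q$. Therefore
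$$X(M)+B^{1/2}\le C\|F\|+C_N\eta(1+t)^{1/2}M^{-N}.$$
Since $P_{>M}(P_{\le M/3}u)^3=0$, and the projections are uniformly bounded on $L^6$, we have
$$\|F\|\le C\sup\|u\|_{L^6(Q)}^2X(M/3).$$
Choose $\eta_N$ so that $C\eta_N^23^N\le1/2$, and iterate down to $M\le1$, where the estimates are trivial.\endpf

\section{Balance laws for the trapped modes}\label{s3}

Fix an integer $n\ge10$. Choose $\chi\in C_0^\infty(0,1)$ with integral one and with vanishing moments of orders $1,\dots,\lceil5n/\delta\rceil$. For a solution of (\ref{eq}), a trapped mode $a$ and $t\ge1$, put
\begin{equation}\label{filter}
x_a(t)=\pi_a\bu(t),\qquad\tx_a(t)=\int_0^1\chi(\tau)\exp(-i\om_at^{\delta/2}\tau)\,x_a(t-t^{\delta/2}\tau)\,d\tau.
\end{equation}
The average $\tx_a$ removes the forced oscillations from $x_a$. We write $|\tx_{[a]}|^2=|\tx_a|^2+|\tx_{-a}|^2$, and similarly for other amplitudes.

We use the chain from a large index $j_0$ on. Define
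\begin{equation}\label{times}
t_a=\beta_a^{-3/4},\qquad T_j=\vr_j^{-8-3\e},\qquad I_j=[\vr_j^{-7},T_j).
\end{equation}
The intervals $I_j$ are disjoint, and $\vr_j^{-0.74}\le t_j\le\vr_j^{-0.75}$. We call $j$ {\it live} at time $t$ if $j\ge j_0$ and $t<T_j$. Our a priori assumptions are
\begin{align}
&\|u(t)\|_{L^6(Q)}\le t^{-1/10},\quad\sigma_a|x_a(t)|\le t^{-1/10}&&\mbox{for all trapped }a,\label{H1}\\
&\sigma_j|\tx_{-j}(t)|\le t^{-2/5}&&\mbox{for all live }j,\label{H2}\\
&\sigma_a|\tx_a(t)|\le t^{-1}&&\mbox{for trapped }a\notin\{\pm j:\ j\mbox{ live}\}.\label{H3}
\end{align}

\begin{theorem}\label{T3}
There is a constant $C_1$, independent of $n$, for which the following holds. Choose successively $\kappa$ small, $N$ large, $T_0$ large, and then $\eta$ small and $j_0$ large. Let $u$ satisfy the assumptions of Lemma \ref{reg}, and let (\ref{H1})--(\ref{H3}) hold on $[T_0/4,t^*]$. Let $T\ge T_0$ and $t\in[T,2T]$, $t\le t^*$.

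i) The left-hand sides in (\ref{H1}) are at most $t^{-1/9}$. For trapped $a\notin\cS_T$ one has $|\tx_a|\le t^{-n}$. Moreover,
\begin{equation}\label{dec}
\Big\|\bu-2\Re\sum_{a\in\cS_T}\tx_a\be_a\Big\|\le t^{-1/4}.
\end{equation}

ii) For each $a\in\cS_T$ there is a $C^1$ function $J_{[a]}(t)\ge0$ such that
\begin{gather}
\big|J_{[a]}-2\om_a|\tx_{[a]}|^2\big|\le t^{-\delta}J_{[a]}+t^{-n},\label{Jx}\\
\dot J_{[a]}\le(G+t^{-1-\delta})J_{[a]}+t^{-n}.\label{upper}
\end{gather}
Here, with $J_j=J_{[j]}$, we put $G=C_1\gamma_j(J_j^2+J_jJ_{j+1})$ on $I_j$ for $j\ge j_0$, and $G=0$ elsewhere. If $a=j$ is live, one may add $-\frac12d_jJ_j$ to the right-hand side of (\ref{upper}).

iii) Put $R_j=\gamma_jJ_j^2J_{j+1}\mathbf 1_{I_j}$ for $j\ge j_0$, and $R_{j_0-1}=0$. If $j$ is live and $t\ge t_j$, then
\begin{equation}\label{kinetic}
\dot J_j=R_{j-1}-2R_j-\tilde d_j(t)J_j+O(t^{-1-\delta}),\qquad0\le\tilde d_j\le2d_j.
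\end{equation}

iv) If $j$ is live and $t\ge t_j$, there is a function $J_j^-\ge0$ which satisfies (\ref{Jx}) with $\tx_{-j}$ in place of $\tx_{[a]}$, and
\begin{equation}\label{mirror}
\dot J_j^-\le t^{-1-\delta}J_j^-+\vr_j^2t^{-1.99}(J_j^-)^{1/2}+t^{-n}.
\end{equation}
\end{theorem}

{\it Proof.} Let $M=T^\kappa$ and $P=P_{\le M}$. In this proof, $F_1\lesssim F_2$ means $F_1\le M^CF_2$, where $C$ depends on $n$ but not on $\kappa$. Only finitely many such exponents occur. We choose $\kappa$ so small that all the factors $M^C$ are at most $T^\e$. By Lemma \ref{reg}, we can then choose $N$ and $T_0$ so that
\begin{equation}\label{high}
\|P_{>M}\bu(t)\|\le T^{-2n},\qquad t\le2T.
\end{equation}
Note that $\sigma_a+|\la_a+i\om_a|\lesssim T^{-2\delta}$ on $\cS_T$. Also, for large $j_0$, the condition $t\ge t_j$ with $j\ge j_0$ implies $j,j+1\in\cS_T$. We divide the proof into seven steps.

\step1 We construct a normal form. Let $z=(z_a)_{a\in\cS_T}$ and $|z|_\sigma=\sum\sigma_a|z_a|$. We write $z^\alpha$ for a monomial in $z$ and $\bar z$, and $\sigma^\alpha$ for its value at $z_a=\sigma_a$.

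To $z_a$ we attach the exponent $\la_a$, the momentum $m_a$, and as weight the unit vector indexed by $[a]$. To $\bar z_a$ we attach $\bar\la_a$, $-m_a$ and the opposite weight. Summation over the factors of $z^\alpha$ defines $\la(\alpha)$, $m(\alpha)$ and the weight $k=k(\alpha)$. Put $|k|=\sum|k_{[a]}|$ and $k\cdot\om=\sum k_{[a]}\om_a$. A monomial is {\it resonant} if it has the weight and the momentum of some $z_a$ or $\bar z_a$.

We seek a real $D(A)$-valued polynomial and a vector field,
$$
\bU(z)=2\Re\sum z_a\be_a+\sum_{3\le|\alpha|\le20n}z^\alpha\bU_\alpha,\qquad\cD=\sum(\la_az_a+Z_a)\pa_{z_a}+{\rm c.c.}
$$
Here only odd degrees occur, and $Z_a=\sum Z_{a,\alpha}z^\alpha$ contains only nonlinear monomials with the weight and momentum of $z_a$. We require that
\begin{equation}\label{nf}
\cD\bU=A\bU+P\bN(\bU)+\mathbf R,
\end{equation}
where $\mathbf R$ contains only terms of degree greater than $20n$.

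The coefficient of $z^\alpha$ in (\ref{nf}) reads $(\la(\alpha)-A)\bU_\alpha=\mathbf G_\alpha$, with the additional term $Z_{a,\alpha}\be_a$ on the left if $\alpha$ is resonant with $z_a$. The source $\mathbf G_\alpha$ lies in the sector $m(\alpha)$ and is determined by lower degrees. For nonresonant $\alpha$, the inverse has norm $\lesssim1$ by Lemma \ref{nonres} i) and (\ref{res}). For resonant $\alpha$, we put $Z_{a,\alpha}=\pi_a\mathbf G_\alpha$ and solve with $\pi_a\bU_\alpha=0$, using Lemma \ref{spec} iii). Conjugate monomials are treated by conjugation. Induction on the degree gives
\begin{equation}\label{coef}
\|\bU_\alpha\|\lesssim\sigma^\alpha,\qquad|Z_{a,\alpha}|\lesssim\sigma_a\sigma^\alpha,\qquad\|\mathbf R\|\lesssim|z|_\sigma^{20n}\quad\mbox{for }|z|_\sigma\le1.
\end{equation}
Indeed, $\bN$ sees only the values on $Q$. The other contributions to $\mathbf G_\alpha$ are multiples of earlier coefficients with the same weight and momentum. In the resonant case $\pi_a$ annihilates them, so (\ref{sig}) supplies the factor $\sigma_a$.

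\step2 We compare $\bu$ with $\bU$. By (\ref{H1}), (\ref{coef}) and the contraction principle, the equations $\pi_a\bU(z)=x_a(t)$, $a\in\cS_T$, determine a $C^1$ curve $z(t)$ with $|z|_\sigma\lesssim T^{-1/10}$ for $T/4\le t\le\min(2T,t^*)$. Put $\bw=P\bu-\bU(z)\in H_T$ and $\xi_a=\dot z_a-\la_az_a-Z_a$. Then
$$
\dot\bw+d\bU(z)\xi=A\bw+P(\bN(\bu)-\bN(\bU))-\mathbf R.
$$
By (\ref{H1}) and (\ref{high}), the last two terms are $\lesssim T^{-1/5}\|\bw\|+T^{-2n}$. Applying the $\pi_a$ gives the same bound for $|\xi|$. Since $T^{-1/5+\e}$ is much smaller than the rate in (\ref{bath}), Duhamel's formula yields
\begin{equation}\label{w}
\|\bw(t)\|+|\xi(t)|\le T^{1-2n},\qquad t\ge T/2.
\end{equation}

\step3 We claim that, for $t\ge T$,
\begin{equation}\label{zx}
\tx_a=z_a+O(T^{-3n/2})\quad(a\in\cS_T),\qquad\tx_a=O(T^{-3n/2})\quad(a\notin\cS_T).
\end{equation}
For $|m_a|>M$ this follows from (\ref{high}). Otherwise, note that the variables $e^{i\om_at}z_a$ solve an autonomous polynomial system, up to the error $\xi$. All its coefficients are $\lesssim T^{-2\delta}$. On the window in (\ref{filter}) we may replace these variables by an exact solution, at the cost $O(T^{2-2n})$. Each time derivative of a monomial in this solution gains a factor $T^{-\delta}$.

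Now $x_a=\pi_a\bU(z)+\pi_a\bw$. By Taylor's formula and the moment conditions, the average reproduces the linear term $z_a$, which is present only for $a\in\cS_T$. Every nonlinear monomial of $\pi_a\bU$ has $|k\cdot\om-\om_a|\gtrsim1$, by our normalization and Lemma \ref{nonres} i). Repeated integration by parts shows that its average is $O(T^{-2n})$. This proves (\ref{zx}).

Put $\rho=T^{-1/8+\e}$. Every live $j$ has $\vr_j\le\rho$. By (\ref{H2}), (\ref{H3}) and (\ref{zx}), we obtain $|z|_\sigma\lesssim\rho$. Assertion i) follows from this, (\ref{high}), (\ref{coef}) and (\ref w).

\step4 We derive the balance identity. Write $\bU=(U,V)$. Let $\langle\cdot,\cdot\rangle$ be the $L^2$ product in the interior, and let $\langle\cdot,\cdot\rangle_\pa$ and $|\cdot|_\pa$ be the $L^2$ product and norm on $y=Y$.

Let $X$ generate the rotation $z_{\pm a}\mapsto e^{-i\phi}z_{\pm a}$. The rotations of all the pairs form a torus which commutes with $\cD$. Pair the second component of (\ref{nf}) with $XU$, and use the first component. We obtain
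\begin{equation}\label{noether}
\cD\langle V,XU\rangle=-\langle V,XU\rangle_\pa+X\int\Big(\frac{V^2-U_y^2-WU_\theta^2-\mu U^2}2-\frac{qU^4}4\Big)+O(T^{1-2n}).
\end{equation}
Define $J_{[a]}$ as the average of $\langle V,XU\rangle$ over the torus, evaluated at $z(t)$. The second term on the right has average zero. Let $U_k,V_k$ be the components of weight $k$. Then, by (\ref w),
\begin{equation}\label{MR}
\dot J_{[a]}=-\sum_kk_{[a]}\cF_k+O(T^{2-2n}),\qquad\cF_k=\Re\langle V_k,-iU_k\rangle_\pa.
\end{equation}
If $k_{[a]}\ne0$, every monomial of weight $k$ has a factor from the pair $[a]$. Hence (\ref{coef}) gives $J_{[a]}=2\om_a|z_{[a]}|^2(1+O(T^{-3\delta/2}))$. With (\ref{zx}), this proves (\ref{Jx}).

\step5 We prove (\ref{upper}). Call a term {\it small} if its norm $|\cdot|_\pa$ is $\lesssim T^{-1/2-\delta}|z_{[a]}|$. Products of two small terms are admissible errors in (\ref{upper}).

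Consider a monomial of $U_k$ or $V_k$ with $k_{[a]}\ne0$, and single out one factor from $[a]$. The monomial is small if its degree is at least five, since it is then $\lesssim\sigma_a\rho^4|z_{[a]}|$. It is also small if it is cubic and one of its two other factors is not a live chain variable $z_j$ or $\bar z_j$, since it is then $\lesssim\sigma_a\rho T^{-2/5}|z_{[a]}|$. So only $|k|=3$ and $|k|=1$ matter.

\smallskip

{\it The case $|k|=3$.} Let $U_k^*$ be the sum of the remaining cubic monomials. They are nonresonant and have a common exponent $\la$. Thus $U_k=U_k^*$ and $V_k=\la U_k^*$, up to small terms. We have $|k\cdot\om|\gtrsim1$ and $|\Im\la+k\cdot\om|\lesssim T^{-2\delta}$. By Young's inequality, up to admissible errors, $-k_{[a]}\cF_k$ is nonpositive if $k_{[a]}k\cdot\om>0$, and is at most $6|k\cdot\om||U_k^*|_\pa^2$ otherwise.

In the latter case we may assume, by conjugation, that $k\cdot\om>0>k_{[a]}$. The monomials are then $z_iz_j\bar z_b$ or $z_i\bar z_j\bar z_b$, with $b\in[a]$ and live indices $i\ge j$. If $i\ge j+2$, the coefficient is $\lesssim\vr_j^5\le\rho^5$, and the term is small.

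Otherwise Lemma \ref{coup} ii) applies. It shows that $z_{j+1}z_j\bar z_b$ gives a small term. Since $\om_j\le C\La'\om_b$, it also shows, with (\ref{gam}), that $z_j^2\bar z_b$ and $z_{j+1}\bar z_j\bar z_b$ contribute at most
$$C_1\gamma_j(J_j^2+J_jJ_{j+1})J_{[a]}.$$
No factor $M^C$ enters here, and $C_1$ does not depend on $n$. If $j$ is live and $t\notin I_j$, then $\gamma_j\le t^{-8/7}$, and this contribution is admissible.

\smallskip

{\it The case $|k|=1$.} By conjugation, let $k$ be the weight of $z_a$. The linear part of $U_k$ has squared boundary norm $(1+o(1))d_a|z_{[a]}|^2$. The nonlinear parts of $U_k$ and $V_k$ are $\lesssim\sigma_a\rho^2|z_{[a]}|\le T^{-1/4-\delta}|z_{[a]}|$. So $\cF_k\ge0$ if $d_a\ge T^{-1/2}$.

Let $d_a<T^{-1/2}$. Up to small terms, $V_k-\la_aU_k$ consists of the terms $Z_be_be^{im_b\theta}$ and $-d_jz_b|z_j|^2U_\alpha$, where $b\in[a]$ and $j$ is live. The former are $\lesssim d_a^{1/2}\sigma_a^2\rho^2|z_{[a]}|$ on the boundary. In the latter, $d_j\le\rho^8$. So all of them are small. By Young's inequality, $\cF_k\ge0$ up to an admissible error. This proves (\ref{upper}).

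Suppose now that $a=j$ is live. Let $z^\alpha=z_{\pm j}|z_i|^2$ with $i$ live. On $[y_2,Y]$, the coefficient $U_\alpha$ solves the equation of Lemma \ref{kin} i). Its interior and boundary sources come from $Z_{\pm j,\alpha}\be_{\pm j}$, and are $\lesssim\vr_j^2\sigma^\alpha$. By (\ref{geo}), $e^{-\Psi(m_j,\om_j)}\le\vr_j^2$. Hence
$$|z^\alpha U_\alpha|_\pa\lesssim\vr_j^3\rho^2|z_{[j]}|\le\rho^5|z_{[j]}|.$$
Thus $U_k$ and $V_k$ equal their linear parts up to small terms. Therefore the weights $\pm k$ contribute
\begin{equation}\label{lin}
-\tilde d_jJ_j+O(T^{-1-3\delta/2}J_j),\qquad d_j/2\le\tilde d_j\le2d_j,
\end{equation}
to (\ref{MR}). This completes the proof of ii).

\step6 We prove iii). Call the monomials $z_i^2\bar z_{i+1}$ with $i$ live, and their conjugates, {\it principal}. The coefficient of $z_i^2\bar z_{i+1}$ in $U$ is $\psi_ie^{i\theta}$, whose boundary norm is at most $C\rho^4$.

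Every other term of $U_k$ or $V_k$ with $|k|\ge3$ is $O(T^{-0.6})$ on the boundary. Indeed, terms of degree at least five are $\lesssim\rho^5$. Cubic terms with a factor which is not a live chain variable are $\lesssim\rho^2T^{-2/5}$. It remains to consider three live variables, with lowest index $i$. By (\ref{coef}), the coefficient is $\lesssim\vr_i^5$ unless the monomial is principal or is, up to conjugation, $z_i^3$ or $z_i^2z_{i+1}$. For the last two, Lemma \ref{kin} i) gains a further factor $\vr_i^2$.

So, besides (\ref{lin}), only the principal monomials contribute more than $O(T^{-1-\delta})$ to (\ref{MR}). The weight of $z_i^2\bar z_{i+1}$ has $k_{[i]}=2$ and $k_{[i+1]}=-1$. Together with its conjugate, it contributes
$$-2k_{[j]}(2\om_i-\om_{i+1})|\psi_i(Y)|^2|z_i|^4|z_{i+1}|^2+O(T^{-1-\delta}).$$
By Step 4, (\ref{H2}) and (\ref{gam}), this equals $-k_{[j]}R_i+O(T^{-1-\delta})$. This proves (\ref{kinetic}).

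\step7 We prove iv). A mode and its mirror have the same frequency, so $\cD$ need not commute with the rotation of $z_{-j}$ alone. Call a monomial $z^\alpha$ of $Z_a$ {\it diagonal} if $z^\alpha\bar z_a$ is a product of factors $|z_b|^2$. Split $Z=Z'+Z''$ and $\cD=\cD'+\cD''$, where the double prime denotes the nondiagonal part.

Let $z^\alpha$ be nondiagonal, and let $n_b$ be the exponent of $z_b$ minus that of $\bar z_b$ in $z^\alpha\bar z_a$. Then $n_{-b}=-n_b$ and $\sum_{m_b>0}n_bm_b=0$, and the $n_b$ are not all zero. There are two possibilities.
\begin{itemize}
\item[(a)] Some $n_b\ne0$ with $b$ outside the live pairs. Then $z^\alpha\bar z_a$ has factors with indices $b$ and $-b$, both subject to (\ref{H3}).
\item[(b)] Only live pairs have $n_b\ne0$. Then $\sum n_i(2^i+1)=0$. If $2^{j_0}>20n+1$, this forces $\sum n_i=\sum n_i2^i=0$. A sum of two powers of two determines its terms, so $\sum|n_i|\ge6$. Hence $z^\alpha\bar z_a$ has at least six mirror factors and six chain factors.
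\end{itemize}
Every monomial of $Z_{-j}$ has a factor from the pair $[j]$. After removing it, we are left with two factors subject to (\ref{H3}) in case (a), and with at least four mirror factors and five chain factors in case (b). Since $T^{-8/5}\rho^5\le T^{-2}$, (\ref{coef}) gives
\begin{equation}\label{nd}
|Z''_{-j}|\lesssim\vr_j^2T^{-2},\qquad\sum_a|z_aZ_a''|\lesssim T^{-2}.
\end{equation}

Now repeat Step 4 with $\cD'$, with the torus which rotates all variables independently, and with $X$ rotating $z_{-j}$ only. This defines $J_j^-$. It equals $|z_{-j}|^2$ times a polynomial in the $|z_b|^2$. The averaged identity (\ref{noether}) acquires one more term, the average of
$$\langle XV,\cD''U\rangle-\langle\cD''V,XU\rangle.$$
This is a polynomial in the $|z_b|^2$, divisible by $|z_{-j}|^2$. Each of its monomials is divisible by a nondiagonal $z^\alpha$. So each either contains a further factor $|z_b|^2$ subject to (\ref{H3}), or has degree at least twelve. The new term is therefore $\lesssim(T^{-2}+\rho^{10})J_j^-$. By (\ref{nd}), we also have
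$$|\cD''J_j^-|\lesssim\vr_j^2T^{-2}(J_j^-)^{1/2}+T^{-2}J_j^-.$$

The terms $\cF_k$ are estimated as in Step 5, with $|z_{-j}|$ in place of $|z_{[a]}|$. The monomials of $U_k^*$ are still nonresonant, since a nondiagonal cubic monomial falls under (a). When Lemma \ref{coup} ii) is applied with a live index $i$ and $b=-j$, we have $m'\ge2^i$. The coefficient is then at most $C\vr_i^{9/2}\le C\rho^{9/2}$ on the boundary, so the term is small. Hence no term $G$ appears. This proves (\ref{mirror}) and completes the proof of Theorem \ref{T3}.\endpf

\section{Proof of Theorem \ref{T2}}\label{s4}

{\it Proof.} Lemma \ref{spec} i) and ii), together with coercivity for $|m|\ge C(1+|\om|)$, give $\|(A+i\om)^{-1}\|\le Ce^{C|\om|}$ for all real $\om$. For a bounded semigroup, such a bound implies $\|e^{tA}A^{-1}\|\le C/\ln(2+t)$; see \cite{B,BD}. This is (\ref{log}) for the linear equation.

Next, let $\bv\in D(A)$, and let $v(t)$ be the first component of $e^{tA}\bv$. Use (\ref{ST}) with $T=t$ and a fixed small $\kappa$. Split $\bv$ into $P_{>M}\bv$, its part in $H_T$, and its components along the modes of $\cS_T$. By (\ref{sig}) and (\ref{bath}),
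$$\|v(t)\|_{H^1(Q)}\le C(1+t)^{-\kappa}\|\bv\|_{D(A)}.$$
Interpolation with the uniform $H^2$ bound gives the rate $(1+t)^{-\kappa/2}$ in $L^\infty(Q)$. Moreover,
$$\|(0,qu^p)\|_{D(A)}\le C\|u\|_{L^\infty(Q)}^{p-1}\|u\|_{H^1}.$$
Let $(p-1)\kappa\ge4$. For small data, Duhamel's formula and a continuity argument give $\|u(t)\|_{L^\infty(Q)}\le C(1+t)^{-\kappa/2}\|\bu(0)\|_{D(A)}$. The nonlinear term is then at most $C(1+t)^{-2}\|\bu(0)\|_{D(A)}$ in $D(A)$. A second use of Duhamel's formula gives (\ref{log}).\endpf

\section{Proof of Theorem \ref{T1}}\label{s5}

{\it Proof.} In Step 2 we shall find a constant $C_0$ which does not depend on $n$. We take $n\ge10$ with
\begin{equation}\label{n}
\tfrac32\delta(n-1)\ge2C_0+5.
\end{equation}
We then fix $\kappa$, $N\ge k$ and $T_0$ as in Theorem \ref{T3}, and finally take $j_0$ large.

\step1 We choose the data. Put $\zeta_j=\exp(-2^{j/2})$ for the chain modes $j\ge j_0$, and $\zeta_a=0$ for all other modes, including the mirrors. Note that $\zeta_j=\vr_j^{o(1)}$. Put $\eta=4\zeta_{j_0}\om_{j_0}^{N+5}$, which tends to zero as $j_0\to\infty$.

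Let $\mathcal T$ be the set of trapped modes with $t_a\ge T_0$. Consider the data
\begin{equation}\label{data}
\bu(0)=2\Re\sum_{a\in\mathcal T}x_a^0\be_a,\qquad|x_a^0|\le\eta\om_a^{-N-5}.
\end{equation}
They form a compact convex subset of $H$, lie in $D(A)$, and are $O(\eta)$ in $C^k$. The corresponding solutions satisfy the assumptions of Lemma \ref{reg}, with $C\eta$ in place of $\eta$. We claim that one of them satisfies
\begin{equation}\label{shoot}
\tx_a(t_a)=\zeta_a,\qquad\forall\;a\in\mathcal T.
\end{equation}

Since $\dot x_a=\la_ax_a+\pi_a\bN(\bu)$, Duhamel's formula gives $\tx_a(t_a)=\vartheta_ax_a^0+r_a$. The number $\vartheta_a$ does not depend on the data, and $|\vartheta_a|=1+O(\La^C\beta_a^{1/4})$. So $|\vartheta_a|\ge1/2$ if $T_0$ is large. By (\ref{sig}) and Lemma \ref{reg},
\begin{equation}\label{ra}
|r_a|\le C\eta^3\sigma_at_a\om_a^{-N}\le C\eta^3\om_a^{-N-6}.
\end{equation}
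Each $r_a$ depends continuously on the data. Hence $x^0\mapsto((\zeta_a-r_a)/\vartheta_a)_a$ maps the set (\ref{data}) continuously into itself. Schauder's theorem gives (\ref{shoot}).

Since $\eta^3+\sum_{j>j_0}\om_j\zeta_j=o(\zeta_{j_0})$, the energy of this solution satisfies
\begin{equation}\label{E0}
E(0)=(1+o(1))\,2\om_{j_0}^2\zeta_{j_0}^2\qquad(j_0\to\infty).
\end{equation}

For large $j_0$, conditions (\ref{H1})--(\ref{H3}) hold on $[T_0/4,2T_0]$, and $|\tx_a(T_0)|\le T_0^{-n}$ for all trapped $a$. Suppose that (\ref{H1})--(\ref{H3}) hold up to a time $t^*$. In Steps 2 and 3, all times are at most $t^*$.

We apply Theorem \ref{T3} with $T=T_0,2T_0,4T_0,\dots$. All the functions $J$ are at most one, because the energy is small. By (\ref{Jx}), at a junction $T$ they jump by $O(T^{-\delta}J+T^{-n})$. This is the size of the error terms in (\ref{upper})--(\ref{mirror}) integrated over $[T,2T]$. We include the jumps in those errors when we integrate.

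\step2 We bound the integral of $G$. By (\ref{kinetic}) and (\ref{shoot}),
\begin{equation}\label{early}
J_j(t_j)=2\om_j\zeta_j^2+O(\vr_j^{\delta/2}),\qquad\dot J_j=R_{j-1}+O(t^{-1-\delta})\quad\mbox{on }[t_j,\vr_j^{-7}).
\end{equation}
The accumulated error is $O(\vr_j^{\delta/2})$, so $J_j\ge\zeta_j^2$ on this interval. On $I_j$ we have
\begin{equation}\label{two}
\left\{\begin{array}{l}
\dot J_j=-2\gamma_jJ_j^2J_{j+1}-\tilde d_jJ_j+O(t^{-1-\delta}),\\[1mm]
\dot J_{j+1}=\gamma_jJ_j^2J_{j+1}+O(t^{-1-\delta}).
\end{array}\right.
\end{equation}
Divide the second equation by $J_{j+1}\in[\zeta_{j+1}^2,1]$ and integrate. This gives
\begin{equation}\label{int1}
\int_{I_j}\gamma_jJ_j^2dt\le2^j.
\end{equation}
The first equation gives
$$\frac d{dt}\ln(J_j+\vr_j^\delta)\le-2\gamma_jJ_jJ_{j+1}+2\gamma_j\vr_j^\delta+C\vr_j^{-\delta}t^{-1-\delta}.$$
The last two terms have integral $o(1)$ over $I_j$, because $\delta>3\e$. Hence $\int_{I_j}\gamma_jJ_jJ_{j+1}dt\le2^jS(y_1)$. An interval $I_j$ meets $[T_0,t]$ only if $7\cdot2^jS(y_1)\le\ln t$. Summing over such $j$, we get
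\begin{equation}\label{gain}
\int_{T_0}^tG\,dt'\le C_0\ln t,
\end{equation}
where $C_0$ depends only on $C_1$ and $S(y_1)$.

\step3 We improve (\ref{H1})--(\ref{H3}) by a factor of two. For (\ref{H1}), this follows from Theorem \ref{T3} i). If $t\le t_a$, then $\sigma_a|\tx_a|\le C\eta/t$ by (\ref{sig}). If $t\in[T,2T]$ and $a\notin\cS_T$, then $|\tx_a|\le t^{-n}$. So we may assume that $t\ge t_a$ and $a\in\cS_T$. In particular, $t_a\ge(t/2)^{3\delta/2}$.

Suppose first that $[a]$ is not one of the pairs $[j]$, $j\ge j_0$. The set of $T$ with $a\in\cS_T$ is an interval. Let $t'\ge\max(T_0,t_a)$ be the first time at which $J_{[a]}$ is defined. Then $J_{[a]}(t')\le Ct'^{-n}$. This follows from (\ref{shoot}) if $t'=t_a$, from the smallness of the data if $t'=T_0$, and otherwise from Theorem \ref{T3} i) on the preceding dyadic interval. By (\ref{upper}), (\ref{gain}) and (\ref n),
$$J_{[a]}(t)\le Ct^{C_0}t_a^{1-n}\le Ct^{-5}.$$

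For a chain pair, use (\ref{upper}) with the damping term, starting at $T_j/4$. Since $d_jT_j=\vr_j^{-\e+o(1)}$, we obtain $J_j\le CT_j^{C_0+1-n}$ on $[T_j/2,T_j]$. Afterwards, $J_j(t)\le Ct^{2C_0}t_j^{1-n}\le Ct^{-5}$ as before. So (\ref{H3}) is improved. For the pair $[j]$, the improved bound already holds from time $T_j/2$ on.

Finally, $J_j^-(t_j)\le Ct_j^{-n}$ by (\ref{shoot}). For $t_j\le t<T_j$, (\ref{mirror}) gives
$$|\tx_{-j}(t)|\le C\vr_j^2t_j^{-0.99}+Ct_j^{(1-n)/2}\le\vr_j^{2.7}.$$
Hence $\sigma_j|\tx_{-j}|\le C\vr_j^{3.7}\le t^{-0.45}$, which improves (\ref{H2}).

The left-hand sides in (\ref{H1})--(\ref{H3}) are continuous in $t$, uniformly in the mode. Therefore these conditions, and the conclusions of Theorem \ref{T3}, hold for all $t\ge T_0$.

\step4 We show that the energy passes along the chain. Put $\mathcal M_j=2^jJ_j(\vr_j^{-7})$. By (\ref{int1}) and (\ref{gam}), there is a time $t'\in[\vr_j^{-7},\vr_j^{-8-\e}]$ with $J_j(t')\le\vr_j^{\e/3}$. By (\ref{two}), on $[\vr_j^{-7},t']$ the sum $J_j+2J_{j+1}$ changes by at most
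$$2d_j\vr_j^{-8-\e}+C\vr_j^{7\delta}\le\vr_j^{\e/2}.$$
From $t'$ to $\vr_{j+1}^{-7}$, the function $J_{j+1}$ decreases by at most $C\vr_j^\delta$, by (\ref{early}). Hence
$$\mathcal M_{j+1}\ge\mathcal M_j-\vr_j^{\e/4}.$$
Also $c_*\mathcal M_{j_0}=(1+o(1))E(0)$, by (\ref{early}) and (\ref{E0}). Since $\sum_{j\ge j_0}\vr_j^{\e/4}=o(\zeta_{j_0}^2)$, we obtain $c_*\mathcal M_j\ge(1-\eta_0)E(0)$ for all $j\ge j_0$, provided $j_0$ is large.

As $j\to\infty$, the four vectors $\be_{\pm j}$, $\overline{\be_{\pm j}}$ become orthogonal, and so do their spectral projections. Each of these vectors has squared norm $(2+o(1))\om_j^2$. By Bessel's inequality, (\ref{dec}) and (\ref{Jx}),
$$E(\vr_j^{-7})\ge(1-o(1))\,\om_jJ_j(\vr_j^{-7})-o(1)=(1-o(1))\,c_*\mathcal M_j-o(1).$$
Since $E$ is nonincreasing, this proves (\ref{nodecay}).

By Lemma \ref{spec} i), every mode of $\cS_T$ has $|m_a|\ge c\ln T$. So (\ref{dec}) gives $\|P_{\le c\ln t}\bu(t)\|\le t^{-1/4}$ for large $t$. This proves the weak convergence. Together with (\ref{nodecay}), it also proves the lower bound in $H^2\times H^1$.

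\step5 We prove smoothness. Suppose that $x_a^0=O(\om_a^{-N'-5})$ for some $N'\ge N$. On bounded time intervals, $\sup_MM^{N'}\|P_{>M}\bu\|$ stays finite. This follows from Gronwall's inequality and the bound $\|P_{>M}(qu^3)\|_{L^2}\le C\|P_{>M/3}u\|_{H^1}$.

By (\ref{H1}), Lemma \ref{reg} applies with the exponent $N'$ from some time on. So its conclusions hold for all $t$, with some constants. Then (\ref{ra}) and the fixed point equation give $x_a^0=O(\om_a^{-N'-6})$. By induction, $\bu(0)$ belongs to the domain of every power of $A$. Since $q$ vanishes near the boundary, the compatibility conditions of all orders hold, and $u$ is smooth.

\step6 It remains to treat internal damping. Work on $(0,Y+1)\times\mathbb T$, with Neumann conditions at both ends and with $Y$ still given by (\ref Y). Let $a_0(y)\in[0,1]$ be smooth, zero on $[0,Y]$, positive on $(Y,Y+1]$, and equal to one on $[Y+\frac12,Y+1]$. Replace the boundary product by $\langle v,w\rangle_\pa=\int a_0v\bar w$. In (\ref{sig}), Lemma \ref{coup} and (\ref{gam}), replace the modulus of the value at $Y$ by the norm $|\cdot|_\pa$. The boundary condition was used in the following five places.

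\begin{itemize}
\item In Lemma \ref{spec}, the dissipation identity now gives $|v^1|_\pa\le\eta^{1/2}$. So $a_0v^1$ may be counted as a source. Multiplication of the equation by $\bar v^0$ times a cutoff gives $v^0_y=O(\eta^{1/2})$ in $L^2$ near $Y+1$. This replaces (\ref{diss}) in i). It also bounds the Cauchy data at $Y+1$ by $\La^C\eta^{1/2}$, as needed in ii). In the formula for $\pi_a$, products of values at $Y$ become integrals against $a_0$.

\item In Lemma \ref{wkb}, the coefficient of the equation for $e_a$ has positive real part on $[Y,Y+1]$. Hence $|e_a|$ decreases there, and $e_a'/e_a=O(m)$. The resulting condition $e_a'(Y)=-\Theta e_a(Y)$, with $\Re\Theta\ge0$ and $\Theta=O(m)$, gives the same estimates on $[0,Y]$. It follows that $|e_a|_\pa=e^{-\Phi_Y+o(m)}$, so (\ref{chain}) is unchanged.

\item In Lemma \ref{kin} i), the maximum principle on $[y_2,Y+1]$ bounds $\sup_{[Y,Y+1]}|v|$ by the same expression, without the boundary source.

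\item In Lemma \ref{coup} i), the limiting Green function is still $\varphi(y)$ times a fixed nonzero solution of the homogeneous equation. This solution has positive norm $|\cdot|_\pa$.

\item In Lemma \ref{reg}, let $h$ decrease to zero inside $(Y+\frac12,Y+1)$. The additional terms are bounded by the $H^1$ norm of $v$ on a compact part of this interval. This norm is controlled by means of a multiplier $h_2(y)v$, where $0\le h_2\le a_0$ and $h_2$ vanishes at the ends of its support as $h$ does at $y_0$. The term $h_2''v^2$ is absorbed exactly as $h'''v^2$ was.
\end{itemize}

With these changes, Sections \ref{s3} and \ref{s4} and Steps 1--5 apply as written. This completes the proof of Theorem \ref{T1}.\endpf

\end{document}
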